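\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}[1][Proof]{\noindent{\it #1:\/}}{$\Box$\vskip 0.08in}
\newcommand{\F}{\mathbb F}
\newcommand{\Mod}{\mathrm{Mod}}

\begin{document}
\begin{center}
{\LARGE Burnside groups and cubes of Dehn twists}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vspace{15pt}

\centerline{Abstract}

{\footnotesize We prove that the cubes of Dehn twists generate a subgroup of finite index in the mapping class group of a closed surface of genus $g$ if and only if $g\neq 4$. The answer was known only for $g\leq 3$, and the index was conjectured to be infinite for every $g\geq 4$. When $g\geq 5$ and $g\not\equiv 1 \pmod 3$, we show that this subgroup is exactly the kernel of the action on the third Burnside group of the surface.}

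\bigskip

In 1957 Coxeter determined when a braid group becomes finite after its generators are given order $n$ \cite{Cox}. The corresponding problem for Dehn twists goes back to Birman's book \cite{Bi}. Humphries settled it for squares, and for cubes in genus at most three \cite{Hu}. Funar then used quantum representations to show that in genus at least three the quotient is infinite unless $n\in\{1,2,3,4,6,8,12\}$ \cite{Fu1}.

We approach the exponent $3$ through an idea of D\k{a}bkowski and Przytycki \cite{DP}. They observed that $n$-fold twisting does not change the quotient of a fundamental group by its $n$th powers, and they studied this quotient through its Lie ring. In their work the quotient is an obstruction to simplifying links. We reverse its role. We prove a Burnside finiteness theorem in which only simple loops are required to have order $3$, and we carry it into the mapping class group by dragging a hole around the surface.

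\section{Open problems}

Let $\Sigma_g$ be the closed oriented surface of genus $g\geq1$ and $M_g=\Mod(\Sigma_g)$ its mapping class group. Let $M_g[n]$ be the subgroup generated by the $n$th powers of all Dehn twists $T_c$.

\begin{enumerate}
\item[(1)] The cube question, left open in \cite{Hu,Fu1}.\\
For which $g\geq 4$ is $M_g/M_g[3]$ finite?
\item[(2)] Funar's homology conjecture for cubes, 2009 \cite[Section 1]{Fu2}.\\
For $g\geq 4$ the group $H_1(M_g[3])$ is not finitely generated.
\item[(3)] Funar's presentation conjecture for cubes, 2009 \cite[Section 1]{Fu2}.\\
For $g\geq 4$ the relations $T_a^3T_b^3T_a^{-3}=T^3_{T_a^3(b)}$ give a presentation of $M_g[3]$.
\end{enumerate}

We answer (1) completely, and we disprove (2) and (3) in every genus $g\geq5$. Let $Q_g$ be the quotient of $M_g$ by the cubes of the nonseparating twists only. It maps onto $M_g/M_g[3]$.

\begin{definition}
\begin{enumerate}
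\item[(1)] The third Burnside group of $\Sigma_g$ is $B_g=\pi_1(\Sigma_g)/(w^3)$, where $w$ runs over all elements.
\item[(2)] Let $\Sigma_{h,1}$ have genus $h$ and one boundary circle. The group $\Gamma_h$ is the quotient of $\pi_1(\Sigma_{h,1})$ by the normal closure of the cubes of all nonseparating simple loops. Killing the boundary loop as well gives $\bar\Gamma_h$.\footnote{Quotients of surface groups by powers of simple loops were studied, for larger exponents, by Funar and Lochak \cite{FL} and by Coulon, Sisto and Wilton \cite{CSW}. For suitable large $n$ the latter authors identify the outer automorphism group of such a quotient with the extended mapping class group modulo $n$th powers of twists.}
\end{enumerate}
\end{definition}

The map $T_c^3$ changes a loop by inserting conjugates of $c^{\pm3}$. It therefore acts trivially on $B_g$, and we obtain homomorphisms
$$Q_g\longrightarrow M_g/M_g[3]\longrightarrow \mathrm{Out}(B_g).$$
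This is the surface form of the invariance theorem of \cite{DP}.

\begin{theorem}\label{main}
\begin{enumerate}
\item[(1)] For $g\geq5$ the kernel of $Q_g\to \mathrm{Sp}(2g,\F_3)$ is a finite $3$-group.
\item[(2)] If $g\geq 5$ and $g\not\equiv1\pmod 3$, then $Q_g\to\mathrm{Out}(B_g)$ is injective.
\item[(3)] The group $M_4/M_4[3]$ is infinite.
\end{enumerate}
Together with \cite{Hu}, this shows that $M_g/M_g[3]$ is finite exactly when $g\neq4$.
\end{theorem}

We write $a^b=b^{-1}ab$ and $[a,b]=a^{-1}a^b$. Longer brackets are left-normed, and $\gamma_k$ is the lower central series. The first homology of the surface under discussion, with coefficients in $\F_3$, is denoted by $H$. It has intersection form $a\cdot b$ and symplectic element $\omega=\sum a_i\wedge b_i$. A loop and its class in $H$ are denoted by the same letter. A pair $(a,b)$ is {\it hyperbolic} if $a\cdot b=1$, and a {\it handle} is a one-holed torus.

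We use three facts of linear algebra, valid in genus at least two.
\begin{itemize}
\item The elements $a\wedge b$, with $(a,b)$ hyperbolic, span $\Lambda^2H$.
\item The elements $a\wedge b\wedge v$, with $(a,b)$ hyperbolic and $v\perp a,b$, span $\Lambda^3H$.
\item An alternating bilinear map which vanishes on orthogonal pairs factors through the intersection form.
\end{itemize}

\section{Reductions by cubes of simple loops}

We show that in genus at least four the cubes of simple loops already force finiteness.

\begin{theorem}\label{surface}
Let $h\geq4$. Then $\Gamma_h$ is a finite $3$-group of class at most $6$. If $3\nmid h$, then $\bar\Gamma_h=B_h$, and this group has class at most $3$.
\end{theorem}

Write $\Gamma=\Gamma_h$, with an interior base point. Two simple loops $x,y$ are {\it dual} if they meet only at the base point, transversally. In that case $x$, $y$, $xy$ and $x^{-1}y$ have trivial cubes. Put $x_i=x^{y^i}$, with indices modulo $3$. The last two cubes give $x_0x_2x_1=x_1x_2x_0=1$. Hence
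\begin{equation}\label{dual}
x_0,x_1,x_2 \mbox{ commute and } x_0x_1x_2=1.
\end{equation}

Cut the surface along $x$. Then $y$ becomes an arc from a point $*^+$ on a new boundary circle $x^+$ to a point $*^-$ on a new boundary circle $x^-$. Let $F_0\subset\Gamma$ be the image of the fundamental group of the cut surface at $*^+$, and put $F_i=F_0^{y^i}$. Thus $F_1$ comes from the loops at $*^-$, and $F_i$ contains $x_i$ and $x_{i-1}$. We use the following subgroups.
\begin{itemize}
\item $\Gamma_x=\{w:w\cdot x=0\}$, which is normal of index $3$ in $\Gamma$.
\item $W(x)$ is the normal closure of $x$ in $\Gamma$, and $A_i$ is that of $x_i$ in $\Gamma_x$.
\item $P_i$ and $R_i$ are the normal closures in $F_i$ of $x_i$ and $x_{i-1}$, respectively.
\item $C_i=C_i(x)=[R_i,R_i]$, and $C(x)=\langle C_0,C_1,C_2\rangle$.
\end{itemize}

\begin{lemma}\label{cut}
\begin{enumerate}
\item[(1)] $[P_i,R_i]=1$ and $\langle x_i\rangle R_i=\langle x_i\rangle P_{i+1}$.
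\item[(2)] $C_i$ is normal in $\Gamma_x$, is centralized by $A_i$, and lies in $A_j$ for $j\neq i$. In particular the three groups $C_i$ commute with each other, and every element outside $\Gamma_x$ permutes them cyclically.
\item[(3)] $W(x)/C(x)$ is abelian.
\item[(4)] If $w\in F_0$ and $w'\in F_1$ are represented by disjoint simple loops in the cut surface, then $[w,w']$ centralizes $C_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a path $p$ from $*^+$ to $*^-$ in the cut surface, put $\alpha(p)=pxp^{-1}$ and $\beta(p)=p^{-1}xp$. These elements generate $R_0$ and $P_1$, respectively. If $p$ is simple, then by (\ref{dual}) the elements $x,\alpha(p),\beta(p)$ commute and have product $1$.

We claim that every $\alpha(p)$ equals $\alpha(p')$ for some simple $p'$. We induct on the number of double points. Write $p=p_1p_2p_3$, where $p_1$ ends on first reaching a double point and $p_2$ ends at the second visit to that point. Slide the second strand back along $p_1$ and over the hole $x^+$. The new path $p''=p_1p_2p_1^{-1}x^{\pm1}p_1p_3$ has fewer double points, and so does $p_1p_3$. By induction $x$ commutes with $\alpha(p_1p_3)$. Hence $\alpha(p'')=\alpha(p)$, which proves the claim.

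The same argument applies to $\beta$. So $x$ centralizes $R_0$, and $\langle x\rangle R_0=\langle x\rangle P_1$. Since $R_0$ is normal in $F_0$, it is centralized by $P_0$. Now conjugate by powers of $y$.

(2) The group $F_0$ is generated by $x$ and by nonseparating simple loops meeting the arc $y$ only at $*^+$. After inverting some of them, each generator $w$ has the property that $wy$ is simple. Putting $w_i=w^{y^i}$, we get $w_0w_2w_1=(wy)^3=1$. Since $\Gamma=\langle F_0,y\rangle$, it follows that
$$\Gamma_x=\langle F_0,F_1,F_2\rangle=\langle F_0,F_1\rangle.$$
By (1), $C_0=[R_0,R_0]=[P_1,P_1]$. This group is normalized by $F_0$ and by $F_1$, lies in $A_2\cap A_1$, and is centralized by $x_0$.

(3) The group $W=\langle R_0,R_1,R_2\rangle$ contains all $x_i$ and $P_i$, and is normalized by $y$. Let $w$ be one of the generators above. By (1) we have $R_i\subset R_{i+1}P_{i+1}$. Hence $R_0^w$ and $R_2^w$ lie in $R_0P_0$, and
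$$R_1^{w}=R_1^{w_1^{-1}w_2^{-1}}=R_1^{w_2^{-1}}\subset R_2P_2 .$$
As $w^3=1$, the group $W$ is normal, and so $W=W(x)$. Modulo $C(x)$ each $R_{i+1}$ is abelian, and therefore commutes with $R_i\subset R_{i+1}P_{i+1}$.

(4) Dragging the hole $x^+$ along $w$ induces an automorphism of $\Gamma$. It replaces each path $p$ by $w^{\pm1}p$, up to a left factor in $P_0$. By (1) it acts on $R_0$ as conjugation by $w^{\pm1}$. Likewise, dragging $x^-$ along $w'$ acts on $P_1$ as conjugation by $w'^{\pm1}$. The two drags have disjoint supports, so they commute. Finally, $C_0\subset R_0\cap P_1$.
\end{proof}

Let $L=\bigoplus L_k$, with $L_k=\gamma_k\Gamma/\gamma_{k+1}\Gamma$, be the associated Lie ring. It is a Lie algebra over $\F_3$ generated by $L_1=H$. It satisfies
\begin{equation}\label{lie}
[y,x,x]=0,\qquad (\mathrm{ad}\,x)^3=0,\qquad [a,b,x,x]=0\ \mbox{ if } a,b\perp x.
\end{equation}
The first identity follows from (\ref{dual}), because the loops dual to $x$ span $H$. It makes $[a,b,c]$ alternating. The second holds because $(\mathrm{ad}\,x)^3$ is a derivation which kills $L_1$. The third holds because $x$ commutes with $[x_2,[a,b]]\in R_0$ for $a,b\in F_0$.

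For $u\perp x$ we may therefore define $\lambda(x,u)\in L_4$ by
$$[y,u,x,x]=(x\cdot y)\,\lambda(x,u)\ \mbox{ for all } y\in H,\qquad \lambda(0,u)=0.$$

\begin{lemma}\label{ring}
\begin{enumerate}
\item[(1)] The elements $\lambda(x,u)$ span $L_4$, and $\lambda(x,u)=-\lambda(u,x)$.
\item[(2)] $\sum_i[a_i,b_i,x,u]=h\,\lambda(x,u)$ for $u\perp x$.
\item[(3)] $L_7=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Modulo the span of the $\lambda$'s, every $[a,b,x,x]$ vanishes, so $[a,b,c,d]$ is alternating. Then $[[a,b],[c,d]]=2[a,b,c,d]$ is both symmetric and antisymmetric in the two pairs, so it is zero.

If $x,u$ are dependent, then $\lambda(x,u)=0$. Otherwise choose $y\perp u$ with $x\cdot y=1$. By (\ref{lie}),
$$\lambda(x+u,u)=[y,u,x,x]-[y,x,u,u]=\lambda(x,u)=\lambda(x,u+x).$$
So $\lambda$ is invariant under $\mathrm{SL}(2,\F_3)$. As it is linear in $u$, it is antisymmetric.

(2) Fix $u\neq0$. For arguments in $u^\perp$ put $\mu(x)=\lambda(x,u)$ and $r(y,x,z)=[u,y,x,z]$. Then $\mu$ is linear, $r$ is antisymmetric in its first two arguments, and
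\begin{equation}\label{r}
r(y,x,x)=(y\cdot x)\,\mu(x).
\end{equation}
Let $(a,b)$ be hyperbolic and orthogonal to $u$ and $y$. By (\ref{lie}),
$$[[u,y],[a,b]]=2r(y,a,b),\qquad [[a,b],[u,y]]=2r(a,b,y).$$
Hence $r(a,y,b)=-r(y,a,b)=r(a,b,y)$. Polarizing (\ref{r}) gives $r(a,b,y)+r(a,y,b)=\mu(y)$. Therefore
\begin{equation}\label{ab}
[a,b,u,y]=r(a,b,y)=-\mu(y)=\lambda(u,y).
\end{equation}
Both sides of (2) are linear in $u$, so we may take $x=a_1$ and $u=a_2$. The term $i=1$ is zero. The term $i=2$ is $[b_2,x,a_2,a_2]=-\lambda(x,u)$. Each other term is $\lambda(x,u)$, by (\ref{ab}). The total is $(h-3)\lambda(x,u)=h\,\lambda(x,u)$.

(3) We keep $u$ fixed and first prove that
\begin{equation}\label{six}
[u,v_1,\dots,v_6]=0\quad\mbox{ for } v_1,\dots,v_6\in u^\perp.
\end{equation}
Modulo $\mu(u^\perp)$ the form $r$ is alternating on $u^\perp/u$, by (\ref{r}), and hence zero, by (\ref{ab}). So it suffices to show that $[\mu(x),a,b,c]=0$ for all $x,a,b,c\in u^\perp$.

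Apply Lemma \ref{cut} to a simple loop $u$ and a dual loop $y$, with $u_i=u^{y^i}$. Let $\mathcal C\subset L$ be the sum of the images of the groups $C_0(u)\cap\gamma_k\Gamma$ in $L_k$. We claim that $\mu(u^\perp)\subset\mathcal C$. For $w\in F_0$, the element $u_2$ commutes with $u_0^w$ and with $u_1^{w_2}$. Thus $[u_2,u_2^w]\in C_0(u)$ is conjugate to $[u_2,u_1^w]^{-1}$. Moreover $u_1^w=u_1^{w_2}[u_1^{w_2},\xi]$, where $\xi=w_2^{-1}w$ has class $\pm[y,w]$ in $L_2$. So $[u_2,u_2^w]$ lies in $\gamma_4\Gamma$ and has class $\pm[y,w,u,u]=\pm\mu(w)$, as claimed.

By Lemma \ref{cut}, $\mathcal C$ is stable under brackets with $u^\perp$ and is killed by $u$. It is also killed by $[a,b]$ for orthogonal $a,b\in u^\perp/u$, since independent orthogonal classes are represented by disjoint simple loops. Hence $[\,\cdot\,,[a,b]]=(a\cdot b)\nu$ on $\mathcal C$ for a single operator $\nu$. This operator commutes with bracketing by any $v\in u^\perp$, as one sees by taking $a,b\perp v$.

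By (\ref{lie}) we have $[\mu(x),x]=0$. So $[\mu(x),a,b]$ is antisymmetric in $x,a$, while
$$[\mu(x),a,b]-[\mu(x),b,a]=(a\cdot b)\nu\mu(x).$$
Using these two rules alternately, three times each, we find
\begin{equation}\label{weyl}
2[\mu(x),a,b]=\nu\big((a\cdot b)\mu(x)+(b\cdot x)\mu(a)-(x\cdot a)\mu(b)\big).
\end{equation}
If $(b,c)$ is hyperbolic and orthogonal to $x$ and $a$, then (\ref{weyl}) gives
$$\nu[\mu(x),a]=[\mu(x),a,b,c]-[\mu(x),a,c,b]=-(x\cdot a)\,\nu[\mu(b),c].$$
The space $u^\perp/u$ has genus at least three. Applying this formula to three mutually orthogonal hyperbolic pairs shows that $\nu[\mu(b),c]$ equals its negative, so it is zero. Hence $\nu[\mu(x),a]=0$ for all $x,a$, and (\ref{weyl}) now gives (\ref{six}).

Call $v_1\otimes\dots\otimes v_7$ {\it good} if one factor is orthogonal to all the factors. Its bracket is a combination of brackets beginning with that factor, so it vanishes by (\ref{six}). It remains to see that good tensors span $H^{\otimes7}$.

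Take a monomial in a symplectic basis which is not good. It uses both letters of each basis pair that it involves, so it involves at most three pairs. Some pair $(a,b)$ contributes an odd number of letters, and some pair $(a',b')$ is unused. Substitute $(a+a',b-b')$ for $(a,b)$, and separately substitute $(a-a',b+b')$. Both results are good. Their sum is twice our monomial plus monomials involving more pairs. Descending induction on the number of pairs completes the proof.
\end{proof}

The Lie ring sees only nilpotent quotients. The next lemma shows that nothing else is present.

\begin{lemma}\label{nilp}
The group $\Gamma$ is nilpotent.
\end{lemma}

\begin{proof}
Suppose not. Finitely generated nilpotent groups are finitely presented. By Zorn's lemma, $\Gamma$ therefore has a non-nilpotent quotient $G$ whose proper quotients are all nilpotent. These are finite $3$-groups, being generated by finitely many elements of order $3$. Any two nontrivial normal subgroups of $G$ intersect nontrivially. We work in $G$. Note that a nonseparating simple loop $x\neq1$ has a dual $y\neq1$, since $y$ can be replaced by $xy$.

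{\it Step 1: $G$ is a finite affine group.} Take dual loops $x,y\neq1$. The groups $C_0(x)$ and $C_j(y)$ lie in $\gamma_2G$, so they normalize each other. Their commutator lies in $C_j(y)$ and is centralized by $x$. It therefore lies in the abelian normal subgroup $\bigcap_jC_j(y)$. Hence $C(x)\cap C(y)$ is metabelian. If this intersection is trivial, then $C(x)$ or $C(y)$ is trivial, and $W(x)$ or $W(y)$ is abelian. In every case $G$ has an abelian normal subgroup $V\neq1$.

The group $V$ is finitely generated and is not a $3$-group, so $V\neq\ell V$ for some prime $\ell\neq3$. The choice of $G$ forces $\ell V=0$, and forces $V$ to be the unique minimal normal subgroup. Thus $G=V\rtimes B$, where $B$ is a $3$-group acting faithfully and irreducibly on $V$. We regard $G$ as a group of affine maps of $V$.

{\it Step 2: commutators in $B$.} Let $x\neq1$ be a nonseparating simple loop. Since $W(x)$ contains $V$ and is generated by elements of order $3$, it is not abelian. So $V\subset C(x)$, and $V$ is the sum of the groups $V_i(x)=V\cap C_i(x)$.

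The group $A_i$ acts trivially on $V_i(x)$. It fixes no nonzero vector of $V_j(x)$ for $j\neq i$, because $A_iA_j=W(x)$ fixes no nonzero vector of $V$. As $\ell\neq3$, we get
$$V=V_0(x)\oplus V_1(x)\oplus V_2(x).$$
A dual loop permutes the summands cyclically.

Take a dual $y\neq1$ and $n\in C_0(x)$. Then $(n-1)V$ lies in $V_0(x)$, so $x$ fixes it pointwise. It is also the sum of its intersections with the $V_j(y)$, which $x$ permutes cyclically. So $(n-1)V=0$. Thus every $W(x)$ has abelian image in $B$, and $\gamma_4B=1$ by Lemma \ref{ring}(1).

A central element of $B$ which fixes a nonzero vector is trivial. The central subgroup $\gamma_3B$ is generated by elements $[x,a,b]$ with $a,b\in\Gamma_x$. These fix $V_0(x)$, so $\gamma_3B=1$. The same reasoning now gives $[x,a]=1$ in $B$ for $a\in\Gamma_x$. Hence $[v,w]=c^{\,v\cdot w}$ in $B$, with $c$ central. We have $c\neq1$, because $A_0$ and $A_1$ act differently. So $c$ fixes no nonzero vector.

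{\it Step 3: a fixed point.} Choose standard generators with $a_1=x\neq1$ and $b_1=y$. Put $s_{2i-1}=a_i^{-1}$ and $s_{2i}=a_i^{b_i}$, so that $s_1\cdots s_{2h}$ is the boundary loop. The $s_j$ are standard generators for the planar surface obtained by cutting along all the $a_i$. Every product of them with increasing indices is therefore a simple loop. The group $F_1$ is generated by $s_1,s_2$ and the $a_i,b_i$ with $i\geq2$.

Let $\Gamma_x$ act on the affine space $V/(V_1(x)+V_2(x))$. There an element with trivial cube and trivial linear part is the identity. So $s_1$ acts trivially. The linear part of $s_2=x[x,y]$ is $c^{\pm1}$, so $s_2$ has a unique fixed point $o$.

We claim that $s_3$ fixes $o$. The linear parts of the $s_j$ commute. Extend scalars to $\bar\F_\ell$, take $o$ as origin, and split the space into the product of their joint eigenspaces. Consider one factor, and let $\epsilon\neq1$ be the eigenvalue of $s_2$ on it. The commutators $s_5s_6$ and $s_7s_8$ have eigenvalues different from $1$. So the same is true of some $s\in\{s_5,s_6\}$ and some $s'\in\{s_7,s_8\}$. One of $s$, $s'$, $ss'$ has eigenvalue $\epsilon^{-1}$; call it $t$.

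The loops $s_2t$, $s_3$, $s_2s_3$ and $s_3t$ are simple and nonseparating. Each is therefore the identity on our factor whenever its eigenvalue is $1$. Thus $s_2t=1$ there. According as the eigenvalue of $s_3$ is $1$, $\epsilon^{-1}$ or $\epsilon$, we get $s_3=1$, $s_3=s_2^{-1}$ or $s_3=t^{-1}=s_2$. This proves the claim.

Up to inversion, each $a_i$ and $b_i$ with $i\geq2$ plays the role of $a_2$ in another standard system with the same $a_1,b_1$. So all of $F_1$ fixes $o$. But $F_1\supset C_0(x)$ contains the nonzero translations in $V_0(x)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surface}]
The first assertion follows from Lemmas \ref{ring}(3) and \ref{nilp}. Let $3\nmid h$. In the Lie ring of $\bar\Gamma_h$ we have $\sum[a_i,b_i]=0$, so its fourth term vanishes by Lemma \ref{ring}(1),(2). Its first three terms are quotients of
$$H,\qquad\Lambda^2H/\langle\omega\rangle,\qquad\Lambda^3H/(\omega\wedge H).$$
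Levi and van der Waerden \cite{LW} proved that the free Burnside group of exponent $3$ has Lie ring $H\oplus\Lambda^2H\oplus\Lambda^3H$. So the displayed groups are exactly the terms for $B_h$, and the surjection $\bar\Gamma_h\to B_h$ is an isomorphism.
\end{proof}

\section{The cube question in genus at least five}

In this section we prove parts (1) and (2) of Theorem \ref{main}. Let $g\geq5$, $h=g-1$ and $Q=Q_g$.

We use the following theorems of Johnson \cite{J1,J2} on the Torelli group $\mathcal I$ of a surface of genus at least three with at most one boundary circle.
\begin{itemize}
\item $\mathcal I$ is generated by finitely many bounding pair maps. It is the normal closure of one such map of genus one.
\item The subgroup $\mathcal K$ generated by separating twists is generated by those of genus one and two. The quotient $\mathcal K/\gamma_2\mathcal I$ is a $2$-group.
\item The Johnson homomorphism identifies $\mathcal I/\mathcal K$ with $\Lambda^3H_1(\,\cdot\,;\mathbb Z)$, taken modulo $\omega\wedge H_1$ in the closed case. It is natural under inclusions, and it is also onto in genus two.
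\end{itemize}

Let $I$ and $K$ be the images in $Q$ of these groups for $\Sigma_g$. The cube of a transvection normally generates the level $3$ congruence subgroup of $\mathrm{Sp}(2g,\mathbb Z)$ \cite{Me}, so $Q/I=\mathrm{Sp}(2g,\F_3)$. Bounding pair maps have trivial cubes in $Q$.

Fix a handle $S$, containing curves $d,e$ which meet once, and let $\Sigma'\cong\Sigma_{h,1}$ be its complement. In $Q$ the twists $T_d,T_e$ generate a quotient of $\langle s,t\mid sts=tst,\ s^3=1\rangle=\mathrm{SL}(2,\F_3)$. Hence $T_{\partial S}=(T_dT_e)^6=1$ in $Q$.

Cut along $d$ and drag one of the two holes around $\Sigma'$. This defines a $\Mod(\Sigma')$-equivariant homomorphism $D_d$ from the fundamental group of the unit tangent bundle of $\Sigma'$ to $Q$ \cite[Section 4.2]{FM}. The fibre goes to $T_d^{\pm1}$. A lift of a simple loop $w$ goes to $(T_{w'}T_w^{-1})^{\pm1}$ times a power of $T_d$, where $w'$ is a band sum of $w$ and $d$. Modulo $\langle T_d\rangle$, the map $D_d$ therefore kills the cubes of nonseparating simple loops, and it kills the boundary loop. So it {\it factors through $\bar\Gamma_h$ modulo $\langle T_d\rangle$}.

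The next lemma is modelled on the classical proof that $K_2$ is central in the Steinberg group \cite{Mi}.

\begin{lemma}\label{central}
If $\phi\in\Mod(\Sigma')$ acts trivially on $\bar\Gamma_h$, then $\phi$ is central in $Q$.
\end{lemma}

\begin{proof}
Each commutator $[D_d(w),\phi]$ is a power of $T_d$. It acts trivially on $H_1(\Sigma_g;\F_3)$, because $\phi$ does, so it is trivial in $Q$. Thus $\phi$ commutes with $T_d$, with $\beta=T_e$, and with $\alpha=T_{w'}T_w^{-1}$ for each nonseparating $w\subset\Sigma'$.

The twist $T_w$ commutes with $\alpha$ and $\beta$, and $w'$ meets $e$ once. The braid relation between $T_{w'}=\alpha T_w$ and $\beta$ gives $T_w=(\alpha\beta\alpha)^{-1}\beta\alpha\beta$. So $\phi$ commutes with $T_d$, $T_e$ and all the $T_w$ and $T_{w'}$. These twists include the Humphries generators of $M_g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(1)]
Put $k=2$ if $3\nmid h$, and $k=5$ otherwise. In both cases $k\leq g-2$. Let $X$ be the image in $Q$ of $\mathcal I(\Sigma')$. The group $\gamma_{k+1}\mathcal I(\Sigma')$ acts trivially on $\pi_1(\Sigma')/\gamma_{k+2}$. By Theorem \ref{surface} and Lemma \ref{central}, $\gamma_{k+1}X$ is central in $Q$. In particular $X$ is nilpotent, hence a finite $3$-group. We must pass from $X$ to $I$.

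Following Church and Putman \cite{CP}, view $\Sigma_{g,1}\subset\Sigma_g$ as a disc with handles $S_1,\dots,S_g=S$ attached in order along its boundary. Let $\Sigma_J$ be the union of the disc and the handles $S_j$, $j\in J$. Write $H_J$ for its homology, and $M_J$ and $I_J$ for the images in $Q$ of its mapping class group and its Torelli group. If $J'$ is an interval disjoint from $J$, then $M_J$ and $M_{J'}$ commute.

For $3\leq|J|\leq g-1$, the group $I_J$ is conjugate into $X$. So it is a finite $3$-group, and its abelianization is a quotient of $\Lambda^3H_J$. It is therefore generated by any subgroups whose Johnson images span $\Lambda^3H_J$. This has two consequences for such $J$.
\begin{enumerate}
\item[(a)] $I_J$ is generated by the $I_{J'}$ with $J'\subset J$ and $|J'|=3$.
\item[(b)] If $J=J_0\sqcup J_1$ and $j\in J_1$, then $I_J$ is generated by $I_{J_1}$ and the $M_{J_1}$-conjugates of $I_{J_0\cup\{j\}}$.
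\end{enumerate}

{\it Step 1: the groups $I_J$ with $|J|=3$ generate $I$.} The groups $M_{\{i,i+1\}}$ generate $Q$. Each of them either commutes with $I_J$ or conjugates it into some $I_{J'}$ with $|J'|\leq4$. By (a), the subgroup generated by the $I_J$ is normal. It contains a bounding pair map of genus one, so it equals $I$.

{\it Step 2: in any quotient of $Q$, an element $f\in I_{\{1,\dots,g-2\}}$ which centralizes $X$ centralizes $I$.} Let $|J|=3$. If $g\notin J$, then $I_J\subset X$. Otherwise apply (b) to $J\cup\{g-1\}$, with $J_1=\{g-1,g\}$ and $j=g-1$. Since $f$ commutes with $M_{J_1}$, it centralizes all the resulting generators.

{\it Step 3: for $m\leq g-2$, the group $\gamma_mX$ is generated modulo $\gamma_{m+1}X$ by $\Mod(\Sigma')$-conjugates of elements of $\gamma_mX\cap I_{\{1,\dots,\max(m,2)\}}$.} For $m=1,2$ this follows from Johnson's theorems, since $\gamma_2X$ is the image of $\mathcal K(\Sigma')$.

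For the inductive step let $m\geq2$ and $f\in\gamma_mX\cap I_{\{1,\dots,m\}}$. The map $v\mapsto[f,v]$ is a homomorphism from $X$ to $\gamma_{m+1}X/\gamma_{m+2}X$. Apply (b) with $J_0=\{1,\dots,m\}$, $J_1=\{m+1,\dots,g-1\}$ and $j=m+1$. Since $f$ commutes with $M_{J_1}$, the image is generated by conjugates of elements $[f,v]$ with $v\in I_{\{1,\dots,m+1\}}$.

{\it Step 4.} Suppose that $\gamma_{m+1}X=1$ in some quotient of $Q$, where $m\leq k$. By Steps 2 and 3, $\gamma_mX$ lies in the centre of the image of $I$. Start with $Q$ modulo its centre, and divide $k$ times by the centre of the image of $I$. This kills $X$, and hence its normal closure $I$. Therefore
\begin{equation}\label{class}
\gamma_{k+1}I \mbox{ is central in } Q.
\end{equation}
So $I$ is nilpotent and generated by finitely many elements of order $3$. It is a finite $3$-group.
\end{proof}

It follows that $M_g[3]$ is finitely generated for $g\geq5$, so Conjecture (2) is false. In genus at least three, powers of twists vanish in the first rational homology of any finite index subgroup containing them \cite{Pu}. Hence $H_1(M_g[3])$ is finite. The presentation in Conjecture (3) would give a map onto $\mathbb Z$, so that conjecture is false too.

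\medskip

\begin{proof}[Proof of Theorem \ref{main}(2)]
Here $k=2$, so $\gamma_3I$ is central in $Q$ by (\ref{class}). A mapping class acting as $-1$ on homology inverts $I/\gamma_2I$, and hence inverts $\gamma_3I$. So $\gamma_3I=1$. Thus $K=\gamma_2I$ is an $\F_3\mathrm{Sp}(2g,\F_3)$-module, which we write additively. It is spanned by the values of the commutator pairing on $\Lambda^3H/(\omega\wedge H)$.

Let $Z\subset I$ be the kernel of $Q\to\mathrm{Out}(B_g)$. Let $\sigma_i\in\Mod(S_i)$ act as $-1$ on the homology of $S_i$, and put $\omega_i=a_i\wedge b_i$.

{\it Step 1: $Z\subset K$.} An element with Johnson image $\theta$ acts on $B_g/\gamma_3$ through the contraction $v\mapsto\iota_v\theta\in\Lambda^2H/\langle\omega\rangle$. Inner automorphisms correspond to $\theta\in\omega\wedge H$. If $\iota_v\theta\in\langle\omega\rangle$ for all $v$, then $\iota_v\iota_v\theta=0$ forces $\theta=0$. So elements of $Z$ vanish in $I/K$.

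{\it Step 2: each $\sigma_i$ acts trivially on $Z$.} It suffices to treat $S=S_g$. Let $H'$ be the homology of $\Sigma'$. The $(-1)$-eigenspace of $\sigma_g$ on $K$ is spanned by the commutators of $\Lambda^3H'$ with $d\wedge\Lambda^2H'$ and with $e\wedge\Lambda^2H'$. The first of these spaces is realized in $X$. The other two are realized in the images of $D_d$ and $D_e$, by dragging around boundaries of handles.

By equivariance, an element of $Z$ in this eigenspace has the form $D_d(w)D_e(v)$, with both factors in $K$. Since $D_e(v)$ fixes the curve $e$, the image of $e$ under $D_d(w)$ is conjugate to $e$ in $B_g$. Collapsing $S$ gives a map $B_g\to B_h$ which kills $e$ and sends this image to a conjugate of $w^{\pm1}$. So $w=1$ in $B_h=\bar\Gamma_h$, and $D_d(w)\in\langle T_d\rangle\cap K=1$. In the same way $D_e(v)=1$.

{\it Step 3: the subspace of $K$ fixed by all $\sigma_i$ is spanned by the twists $z_{ij}$ about $\partial\Sigma_{\{i,j\}}$.} This subspace is spanned by commutators of basis trivectors in which each handle contributes an even number of the six letters. Each of these lies in the image of some $\mathcal K(\Sigma_J)$ with $|J|=3$. That image is generated by twists of genus two.

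Let $D$ denote dragging of the boundary of $\Sigma_J$. It takes values in $I_J$. Up to a power of the boundary twist, a twist of genus two is $D$ of the boundary of a complementary handle, that is, $\pm[D(a),D(b)]$. The map $a\wedge b\mapsto[D(a),D(b)]$ is linear and equivariant on $\Lambda^2H_J$, whose fixed subspace is spanned by the $\omega_i$. So the fixed part of our image is spanned by the three $z_{ij}$ with $i,j\in J$ and by the boundary twist. By the lantern relation, the boundary twist is the sum of these three.

{\it Step 4.} Dragging $S_i$ around the closed surface of genus $g-1$ gives a homomorphism from its fundamental group to $I$. The surface relation becomes $\sum_{j\neq i}z_{ij}=0$.

Up to an overall sign, $z_{ij}$ acts on $B_g$ through the map $H\to\Lambda^3H/(\omega\wedge H)$ which is $v\mapsto(\omega_i+\omega_j)\wedge v$ on $H_{\{i,j\}}$ and is zero on the other handles. Suppose that $z=\sum_{i<j}n_{ij}z_{ij}\in Z$, and put $n_{ji}=n_{ij}$. Then $z$ acts as conjugation by an element of $\gamma_2B_g$, that is, through $v\mapsto\xi\wedge v$ for some $\xi\in\Lambda^2H$. Averaging over the $\sigma_i$, we may assume that $\xi=\sum m_j\omega_j$.

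Evaluating on $H_{\{i\}}$ shows that $n_{ij}-m_j$ does not depend on $j\neq i$. Since $n_{ij}$ is symmetric, it follows that $n_{ij}=t_i+t_j$ for some $t_i\in\F_3$. Hence $z=\sum_it_i\sum_{j\neq i}z_{ij}=0$.
\end{proof}

\begin{remark}
Changing a Heegaard gluing by $T_c^{\pm3}$ is a surgery of slope $\pm\frac13$ on $c$, relative to the surface framing. After stabilizing to genus at least five, Theorem \ref{main}(1) shows that closed oriented $3$-manifolds of bounded Heegaard genus fall into finitely many classes under such surgeries.
\end{remark}

\section{Limitations of the Burnside method}

The argument above needs four handles besides $S$. We show that the restriction is essential. In genus four the finite group $\mathrm{Out}(B_4)$ misses an infinite part of $M_4/M_4[3]$.

The linear representation below comes from the known action of the mapping class group on a Heisenberg group (compare \cite{BPS}).

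\begin{lemma}\label{weil}
There are a unitary representation $T_c\mapsto t_c$ of $M_4$ on $V=\mathbb C^{81}$ and a primitive cube root of unity $\eta$ such that $t_c^3=1$ for all $c$, and $t_c$ is the scalar $\eta$ when $c$ is separating of genus two.
\end{lemma}

\begin{proof}
Let $\tilde H$ be the first homology, over $\F_3$, of the unit tangent bundle of $\Sigma_4$. The Euler number is divisible by $3$, so the fibre class $z$ is nonzero. An oriented simple curve $c$ has a tangent lift $\tilde c\in\tilde H$, which changes sign when $c$ is reversed. We use two standard formulas \cite{HJ}:
\begin{itemize}
\item $T_c(u)=u\pm(u\cdot c)\tilde c$, with a universal sign;
\item for a suitable orientation of $z$, the lifts of the oriented boundary curves of a subsurface $R$ add up to $-\chi(R)z$.
\end{itemize}

Put $\epsilon=e^{2\pi i/3}$. The Schr\"odinger representation gives unitary operators $E(u)$, $u\in\tilde H$, acting irreducibly on $V$, with $E(z)=\epsilon$ and $E(u)E(v)=\epsilon^{-u\cdot v}E(u+v)$. We say that $c$ has {\it charge} $m\in\F_3$ on the subspace where $E(\tilde c)=\epsilon^m$. The charges of the boundary curves of a pair of pants add up to $1$.

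Define $t_c=\eta^{1-m^2}$. Thus $t_c$ is $\eta$ where the charge is zero, and is $1$ elsewhere. The operator $E(u)$ raises the charge by $c\cdot u$. For $\eta=\epsilon^s$ this gives
$$t_cE(u)t_c^{-1}=E\big(u+s(c\cdot u)\tilde c\big).$$
We choose $s=\pm1$ so that the right side is $E(T_cu)$.

By Luo's form of Gervais' theorem \cite{Luo}, $M_4$ is presented by all twists and the following relations: the twist about a trivial curve is $1$; disjoint twists commute; the lantern relation holds; and, for curves $a,b$ meeting once and filling a handle $R$,
$$T_aT_bT_a^{-1}=T_{T_a(b)},\qquad (T_aT_bT_a)^4=T_{\partial R}.$$
Trivial curves and boundaries of handles have charge $\pm1$, so $t_c=1$ for them. The commutation and conjugation relations are clear. The operator $(t_at_bt_a)^4$ commutes with every $E(u)$, so it is a scalar. It equals $1$, because $t_a$ and $t_b$ each fix a subspace of codimension $27$.

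In a lantern all seven operators commute. If three boundary curves have charges $k_i+1$, then the fourth has charge $\pm(k_1+k_2+k_3+1)$ and the interior curves have charges $\pm(k_i+k_j+1)$. With $f(k)=1-(k+1)^2$, the relation reads
$$\sum_{i<j}f(k_i+k_j)=f(k_1+k_2+k_3)+\sum_if(k_i).$$
This holds for every quadratic $f$ with $f(0)=0$. Finally, a separating curve of genus two has charge $3=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(3)]
Take the Humphries curves: a chain $c_1,\dots,c_8$ and a curve $c_0$ meeting only $c_4$. Write $T_i$ and $t_i$ for their twists and operators.

If $a,b$ meet once, then on any subspace invariant under $E(\tilde a)$ and $E(\tilde b)$ the three charges of each curve have equal multiplicities. If the subspace is nonzero, then $t_a$ and $t_b$ have a common nonzero fixed vector in it.

Let $a$ be a boundary curve of a neighbourhood of $c_6\cup c_7\cup c_8$. Orient it as a boundary curve of the pair of pants which it bounds with $c_6$ and $c_8$. Consider the nonzero subspace where $c_4$ has charge $0$ and $a$ has charge $1$. On it $c_6$ and $c_8$ have opposite charges, so $t_6=t_8$. Apply the previous paragraph in this subspace, first to $c_1,c_2$ and then to $c_6,c_7$. We obtain $v\neq0$ with
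$$t_4v=\eta v,\qquad t_jv=v\quad(j=1,2,6,7,8).$$

Let $T_4$ act on $V$ by the affine map $p\mapsto t_4p+v$, and let every other $T_i$ act by $t_i$. Then $T_4$ fixes $v/(1-\eta)$, so it has order $3$. It commutes with $T_j$ for $j=1,2,6,7,8$. For $j=0,3,5$ the operators $E(\tilde c_4)$ and $E(\tilde c_j)$ have no common eigenvector, so the fixed spaces of $t_4$ and $t_j$ span $V$. Hence $T_4$ and $T_j$ have a common fixed point, and they inherit the braid relation from their linear parts. We have defined an affine action of the Artin group of the Humphries graph.

By Matsumoto's theorem \cite{Mat}, $\Mod(\Sigma_{4,1})$ is the quotient of this Artin group by
$$(T_2T_3T_4T_0)^{10}=(T_1T_2T_3T_4T_0)^6,\qquad (T_0T_2\cdots T_6)^{12}=(T_0T_1\cdots T_6)^9.$$
Each of the four words is central in the Artin subgroup generated by its letters. So both relators commute with $(T_2T_3T_4T_0)^{10}$. The linear part of this element is that of a twist of genus two, namely $\eta$. The relators act as translations, and a translation commuting with a map of linear part $\eta$ is trivial. So the action descends to $\Mod(\Sigma_{4,1})$.

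The kernel of $\Mod(\Sigma_{4,1})\to M_4$ is normally generated by the boundary twist and one drag along a nonseparating curve. These two elements, and the cubes of separating twists, have trivial linear part. Each commutes with some twist of genus two, so each acts trivially. The action therefore descends to $M_4/M_4[3]$.

If this group were finite, it would fix a point of $V$. That point would be fixed by $(t_5t_6t_7t_8)^{10}=\eta$, so it would be $0$. But $T_4(0)=v\neq0$.
\end{proof}

The exponents $8$ and $12$, which were also left open in \cite{Fu1}, do not need Burnside groups.

\begin{theorem}
For $g\geq2$ and $n=8,12$ the group $M_g/M_g[n]$ is infinite.
\end{theorem}

\begin{proof}
Consider the projective $SU(2)$ quantum representation at a primitive $4n$th root of unity $A$. Its image is infinite \cite[Theorem 1.1]{Fu1}. The twist $T_c$ has eigenvalue $(-1)^jA^{j(j+2)}$ where $c$ has colour $j$. So $T_c^n$ acts by $1$ on even colours and by $A^{3n}$ on odd colours.

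Since $4\mid n$, the space is a direct sum indexed by spin structures, and on each summand the parity of the colour of every curve is fixed \cite[Section 7]{BHMV}. Thus $M_g[n]$ acts on each summand by fourth roots of unity. Its image is finite, so its index is infinite.
\end{proof}

\section{Conclusion}

The quotient $M_g/M_g[3]$ is finite in every genus except four. For $g\geq5$ with $g\not\equiv1\pmod3$, the third Burnside group is a complete obstruction: a mapping class is a product of cubes of Dehn twists and their inverses exactly when it is trivial in $\mathrm{Out}(B_g)$.

Two questions remain. For $g=7,10,13,\dots$ we have proved that $Q_g$ is finite, but we have not determined the kernel of its action on $B_g$. We also have not decided the finiteness of $M_g/M_g[4]$ and $M_g/M_g[6]$ for $g\geq3$, except that $M_4/M_4[6]$ is infinite by Theorem \ref{main}(3). These are the other two exponents greater than $2$ for which free Burnside groups are known to be finite.

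\end{document}
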